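# The dynamical Manin–Mumford and Bogomolov conjectures for endomorphisms of the projective plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every endomorphism of $\mathbb P^2$ of degree at least two in characteristic zero, an irreducible curve containing infinitely many preperiodic points is preperiodic. Over $\overline{\mathbb Q}$ we prove the same for curves with infinitely many points of small canonical height. The images of a counterexample would converge to the Green current. We show that a Green current which is a limit of curves of bounded genus belongs to a very special map.

## 1. Introduction

Let $f$ be an endomorphism of $\mathbb P^2$ of degree $d\ge2$. An irreducible curve is *preperiodic* if its orbit under $f$ is finite, and *wandering* otherwise.

**Theorem A.** *Over an algebraically closed field of characteristic zero, every irreducible curve $C\subset\mathbb P^2$ containing infinitely many preperiodic points of $f$ is preperiodic.*

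**Theorem B.** *Suppose that $f$ and the irreducible curve $C$ are defined over $\overline{\mathbb Q}$ and that $C$ is wandering. Then, for some $\varepsilon>0$, only finitely many points of $C(\overline{\mathbb Q})$ have canonical height less than $\varepsilon$.*

These are S. Zhang's dynamical Manin–Mumford and Bogomolov conjectures [Z1] for $\mathbb P^2$, in their original form. That form fails on some abelian surfaces [GTZ] and, as noted in [DFR1], on $\mathbb P^3$.

**Previous results.** Apart from maps coming from algebraic groups, the Manin–Mumford conjecture was known for:

- split maps of products of projective lines (Ghioca–Nguyen–Ye; see [GNY] for two factors);
- very general endomorphisms (Fakhruddin [Fa]);
- lifts of Frobenius, in the version for periodic points (Xie [Xi]).

Dujardin, Favre and Ruggiero [DFR1] proved Theorems A and B when $f$ is a regular polynomial map and some point of $C$ at infinity is not eventually superattracting. Their study of skew products of small relative degree [DFR2] grew out of the remaining case, which was left open. Gauthier and Taflin [GT] recently proved sparsity and uniformity results for general maps and curves of bounded degree. Gauthier and Y. Zhang [GZ] settled the analogous problem for Hénon maps.

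Theorems A and B make no assumption on $f$. The following rigidity theorem, used in their proof, is also new.

**Theorem C.** *Let $f$ be an endomorphism of $\mathbb P^2(\mathbb C)$ with Green current $T$. Let $X$ be a compact Riemann surface and $\phi_n:X\to\mathbb P^2$ holomorphic maps of degrees $N_n\to\infty$ such that $N_n^{-1}\phi_{n*}[X]\to T$. Then one of the following holds.*

1. *$f$ has a totally invariant (possibly reducible) curve.*
2. *$f$ is a Lattès map.*
3. *An endomorphism of a normal projective surface is semiconjugate, by finite morphisms, both to an iterate of $f$ and to a split map $(f_1,f_2)$ of $\mathbb P^1\times\mathbb P^1$. The $f_i$ have equal degrees, are not Lattès maps, and have no exceptional points.*

**Outline.** Suppose that $C$ is a wandering curve of height zero. Section 2 shows that $f^n(C)$ meets any fixed curve of height zero in points of small average height. Section 3 excludes totally invariant curves, which already settles the case left open in [DFR1, DFR2] over $\overline{\mathbb Q}$. Section 4 shows that a subsequence of the curves $f^n(C)$ converges to $T$. Section 5 proves Theorem C, and Section 6 concludes.

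Woven currents and arithmetic equidistribution were combined, for a different problem, by Ji and Xie [JX]. Tapiero [Ta] obtained invariant foliations from a product structure of the equilibrium measure. Other borrowed ideas are credited where they are used.

**Conventions.** Curves are irreducible, except that totally invariant curves may be reducible. A current is *continuous* if it is positive and closed, of bidegree $(1,1)$, with continuous local potentials. We use the following standard facts freely.

- A positive closed current dominated by a continuous current is continuous.
- Continuous currents and their products give no mass to proper analytic sets.
- If $R$ is continuous, then $S\mapsto S\wedge R$ is weakly continuous on positive closed currents. Also $\int u\,dd^cv\wedge R=\int v\,dd^cu\wedge R$ for quasi-psh $u,v$.
- If $T$-psh functions $u_n$ tend to $u$ in $L^1$, with $T$ continuous, then $\limsup u_n\le u$ everywhere. Also $\int u_nR\wedge R'\to\int uR\wedge R'$ for continuous $R,R'$.

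## 2. Wandering curves of height zero

Let $Y$ be a normal projective surface over $\overline{\mathbb Q}\subset\mathbb C$, with an endomorphism $f$ such that
$$\text{every Weil divisor $D$ is $\mathbb Q$-Cartier and }f^*D\sim_{\mathbb Q}dD.\tag{2.1}$$
Each $D$ has a canonical adelic metric $\overline D$ [Z1]. Let $T_D$ be its curvature on $Y(\mathbb C)$, which is continuous if $D$ is ample. Fix an ample $L$, let $\hat h\ge0$ be its canonical height, and put $T=T_L$ and $\mu=T^2/L^2$.

A curve is *small* if it contains a sequence of distinct points with $\hat h\to0$. This does not depend on $L$. Invariant curves and images of small curves are small. We work over a number field over which the objects considered are defined, and use two facts.

**(H1)** We have $\overline D\cdot\overline L^2=0$, and $(\overline D\cdot\overline L)|_Z=0$ for every small curve $Z$. The first equality follows from invariance. For the second, Zhang's inequality [Z1, Theorem 1.10] gives $\overline D^2|_Z=0$ for every ample $D$, and we polarize.

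**(H2)** (Yuan [Yu].) Let $V$ be $Y$ or a small curve. At every place $v$, the Galois orbits of a generic sequence in $V$ with $\hat h\to0$ equidistribute to the probability measure $\mu_{V,v}$ proportional to $c_1(\overline L|_V)_v^{\dim V}$.

Applying (H2) to all ample classes near $L$ gives $T_D\wedge T=(D\cdot L)\mu$.

Let $C$ be small and wandering. Write $C_n=f^n(C)$ and
$$S_n=d^{-n}f^n_*[C]=T_C+dd^cu_n,\qquad \int u_n\,d\mu=0 .$$

**Lemma 2.1.** *We have $dd^cu_n\wedge T\to0$. For every small curve $Z$,*
$$d^{-n}\,\hat h(f^n_*C\cdot Z)\to0\qquad\text{and}\qquad\int u_n\,[Z]\wedge T\to0 .$$
*Here $\hat h$ is extended linearly to zero-cycles.*

*Proof.* The $C_n$ are distinct, so a diagonal sequence of points of small height on them is generic in $Y$. Thus (H2) gives $\mu_{C_n,v}\to\mu_{Y,v}$ for all $v$. At the complex place this is the first assertion.

Let $s$ be the section with divisor $Z$, and put
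$$\varphi_v=\log\|s\|_v-\int\log\|s\|_v\,d\mu_{Y,v}.$$
By (H1) and the induction formula for heights [CT], the subtracted constants sum to zero, with the usual weights on places. For large $n$, the same formula on $C_n$ gives
$$0\le\frac{\hat h(f^n_*C\cdot Z)}{d^n(C\cdot L)}=\sum_v\int\varphi_v\,d\mu_{C_n,v}.$$
Outside a finite set of places, $\varphi_v\le0$. Each $\varphi_v$ is upper semicontinuous, so each term on the right has nonpositive upper limit. Hence the left side and every term tend to zero. Finally, at the complex place,
$$\int u_n[Z]\wedge T=\int u_n\,dd^c\varphi\wedge T=\int\varphi\,dd^cu_n\wedge T=\int\varphi\,S_n\wedge T\to0.\qquad\square$$

## 3. Totally invariant curves and points

**Lemma 3.1.** *Let $T$ be a continuous current on a smooth projective surface, with $\int T^2=1$. If $u$ is $T$-psh and $dd^cu\wedge T=0$, then $u\le\int u\,T^2$ everywhere.*

*Proof.* Put $w=\max(u,-j)$. On the open set $\{u<-j\}$ we have $dd^cw=0$, and elsewhere $u=w$. So
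$$\int w\,dd^cw\wedge T=\int u\,dd^cw\wedge T=\int w\,dd^cu\wedge T.\tag{3.1}$$
The right side vanishes, hence $dw\wedge d^cw\wedge T=0$. By Cauchy–Schwarz, $wT$ is closed.

After an affine change of $w$ we have $0\le w\le1$, so $wT$ is continuous. For every continuous $R$, regularizing its potential gives $(wT)\wedge R=w\,(T\wedge R)$. The Hodge index inequality for the classes of $wT$ and $T$ therefore reads
$$\int w^2\,T^2\le\Big(\int w\,T^2\Big)^2.$$
Thus $w$ is constant $T^2$-almost everywhere for every $j$, and so is $u$. The domination principle [BEGZ, Corollary 2.5] says that a $T$-psh function which is at most $c$ almost everywhere for $T^2$ is at most $c$ everywhere. $\square$

**Proposition 3.2.** *Assume (2.1). Let $E\subset Y$ be a curve with $f^*E=dE$ whose normalization is a bijection $\mathbb P^1\to E$. If $C$ is small and wandering, every point of $C\cap E$ is an exceptional point of the rational map $f|_E$.*

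*Proof.* Put $\rho=C\cdot E$. The projection formula gives $d^{-n}f^n_*C\cdot E=f^n_*\rho$. By Lemma 2.1, $d^n\hat h(\rho)\to0$, so $\rho$ is supported on preperiodic points. Along a subsequence, $f^n_*\rho$ is therefore a fixed cycle $\sum a_q[q]$ supported on periodic points, with $a_q>0$.

Let $\mu_E$ be the equilibrium measure of $f|_E$, and define $\psi$ by
$$dd^c\psi=\sum a_q(\delta_q-\mu_E),\qquad\int\psi\,d\mu_E=0.$$
Along the subsequence, $u_n|_E-\psi$ is a constant, which tends to $0$ by Lemma 2.1.

Since $T_C\le\kappa T$ for some $\kappa$, we may assume that $u_n\to u$ in $L^1$ on a resolution of $Y$. Then $dd^cu\wedge T=0$ and $\int u\,d\mu=0$. Lemma 3.1 gives $u\le0$, hence $\psi\le0$. The function $\psi$ has mean zero and is continuous with values in $[-\infty,0]$, so it vanishes on the Julia set of $f|_E$.

Each $q$ therefore lies in a Fatou component, and $-\psi$ is the sum of the Green functions of these components with poles $q$ and weights $a_q$. Thus
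$$\sum a_q\omega_q=\Big(\sum a_q\Big)\mu_E,$$
where $\omega_q$ is harmonic measure seen from $q$. If $f^k(q)=q$, then $\omega_q$ is $f^k$-invariant, and ergodicity gives $\omega_q=\mu_E$.

By Lopes's theorem [Lo, OS], a rational map that fixes $\infty$ in its Fatou set, and whose equilibrium measure is harmonic measure from $\infty$, is a polynomial. So each $q$ is exceptional, and so are its preimages. $\square$

In particular, $C$ avoids the points of small relative degree studied in [DFR2]. To treat exceptional points we blow up.

From now on $f$ acts on $\mathbb P^2$. For each point $q$ of $\mathbb P^2(\overline{\mathbb Q})$, or infinitely near to such a point, let $e_q$ be the total transform of its exceptional curve. The $e_q$ are orthonormal for minus the intersection form. As in [BFJ], let $H=\bigoplus_pH_p$ be the Hilbert space they span, decomposed according to the point $p\in\mathbb P^2$ below $q$.

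Since $f$ is finite, $U=f^*/d$ is an isometry of $H$ into itself. For $a\in H_{f(p)}$, the component of $Ua$ in $H_p$ has squared norm $d^{-2}\deg_p(f)\|a\|^2$.

Suppose that $f^{-1}(p)=\{p\}$. We use the valuative tree $\mathcal V$ at $p$ [FJ1], over $\overline{\mathbb Q}$ (see [Jo] for general ground fields). It consists of the semivaluations centred at $p$ with $\nu(\mathfrak m_p)=1$. Put $f_*\nu=\nu\circ f^*$. For a divisorial valuation $\nu$, put $\zeta_\nu=\sum_q\nu(e_q)e_q\in H_p$. Then
$$\zeta_{f_*\nu}=d\,U^*\zeta_\nu.\tag{3.2}$$
For $\nu\in\mathcal V$, the number $\|\zeta_\nu\|^2$ is the skewness of $\nu$, which is strictly increasing on $\mathcal V$. Call $\nu$ *fixed* if $f_*\nu=d\nu$.

**Proposition 3.3.** *Let $C$ be small and wandering, and let $p\in C$ satisfy $f^{-1}(p)=\{p\}$. Then no quasimonomial valuation at $p$ is fixed.*

*Proof.* We first describe the fixed set near a fixed quasimonomial valuation $\nu_0$. Given birational coordinates $(z,w)$ centred at a crossing of two exceptional curves, let $\nu^s$ be the monomial valuation with weights $(1,s)$.

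*Irrational case.* Up to scaling, $\nu_0=\nu^{s_0}$ in suitable coordinates, with $s_0$ irrational. The initial monomials of $f^*z$ and $f^*w$ must be $z^d$ and $w^d$. This persists for $s$ near $s_0$, so all these $\nu^s$ are fixed.

*Divisorial case.* Up to scaling, $\nu_0=\operatorname{ord}_E$. By (3.2), $U^*\zeta_{\nu_0}=\zeta_{\nu_0}$. As $U$ is an isometry, it follows that $f^*\zeta_{\nu_0}=d\zeta_{\nu_0}$.

Now $\zeta_{\nu_0}$ is the divisor of Zariski's simple complete ideal $\mathfrak a$ attached to $E$. The blow-up $Y$ of $\mathfrak a$ is normal, and $E$ is its only exceptional curve. Since $f^*\mathfrak a$ and $\mathfrak a^d$ have the same integral closure, $f$ lifts to $Y$ with $f^*E=dE$. Thus (2.1) holds. The exceptional divisor of a resolution is a tree of smooth rational curves, so the normalization $\mathbb P^1\to E$ is bijective. The points of $E$ are the tangent directions of $\mathcal V$ at $\nu_0$.

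For $q\in E$, choose coordinates as above on a smooth model, with $E=\{z=0\}$ and $q$ the origin. The $\nu^s$ with $s$ small form a segment in the direction $q$. We claim that this segment is pointwise fixed if and only if $q$ is a fixed exceptional point of $f|_E$.

If it is pointwise fixed, then $\nu^s(f^*w)=ds$ says that $f|_E$ fixes $q$ with local degree $d$. Conversely, suppose that $q$ is a fixed exceptional point. For small $s$, the initial monomials of $f^*z$ and $f^*w$ are $z^dw^k$ and $w^d$, for some $k\in\mathbb Z$. So $f_*\nu^s$ is monomial with weights $(d+ks,ds)$. Near $q$, the divisor $\zeta_{\nu_0}$ has an equation $z^aw^b$ with $a>0$. Its invariance gives
$$a(d+ks)+bds=d(a+bs).$$
Hence $k=0$, which proves the claim.

Now suppose that $\nu_\star$ is quasimonomial and fixed. Replace $f$ by $f^2$, so that if $\nu_\star$ is divisorial, the exceptional points on its divisor are fixed. Let $\nu_\gamma$ be the semivaluation of a branch $\gamma$ of $C$ at $p$. Let $[\nu_\star,\nu_0]$ be the maximal initial segment of $[\nu_\star,\nu_\gamma]$ that is pointwise fixed.

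If $\nu_0=\nu_\gamma$, then $f(C)=C$, which is excluded. If $\nu_0$ is irrational, the segment extends, contrary to maximality.

If $\nu_0$ is divisorial, Proposition 3.2 shows that the direction of $\gamma$ is an exceptional point of $f|_E$. This point is fixed. For $\nu_0=\nu_\star$ we arranged this. Otherwise the direction of $\nu_\star$ is a fixed exceptional point, and there are at most two exceptional points. So the segment again extends, a contradiction. $\square$

**Corollary 3.4.** *Suppose that $f$ has a small wandering curve $C$, and put $N_n=d^n\deg C$.*

1. *$f$ has no totally invariant curve.*
2. *Along some subsequence, $\operatorname{mult}_q(f^n_*C)=o(N_n)$ for every $q\in\mathbb P^2(\overline{\mathbb Q})$.*

*Proof.* (1) A totally invariant curve is a union of lines [FS, CL]. After iterating, suppose that $E$ is a totally invariant line. By Proposition 3.2, a point $p\in C\cap E$ is exceptional for $f|_E$, and we may assume it is fixed. In local coordinates,
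$$f^*z=z^d\cdot\text{unit},\qquad f^*w=w^d\cdot\text{unit}+O(z).$$
The monomial valuations with weights $(1,s)$, $0<s<1/d$, are fixed. This contradicts Proposition 3.3.

(2) Let $m_n(q)=\operatorname{mult}_q(f^n_*C)/N_n\in[0,1]$, where $q$ may be infinitely near. Let $\zeta$ be a pointwise limit of Cesàro means of $(m_n)$. It suffices to show that every such $\zeta$ is zero. Indeed, the Cesàro means of $\sum_j2^{-j}m_n(q_j)$ then tend to zero, for an enumeration $(q_j)$ of the points.

By the formulas of Noether and Bézout, $\sum_qm_n(q)m_{n'}(q)\le1$ for $n\ne n'$. Thus $\zeta\in H$. The projection formula gives $\langle m_{n+1},e_q\rangle=\langle m_n,Ue_q\rangle$. So $U^*\zeta=\zeta$, and hence $U\zeta=\zeta$. In particular,
$$\|\zeta_p\|^2=d^{-2}\deg_p(f)\,\|\zeta_{f(p)}\|^2.$$

Suppose that $\zeta\ne0$. The finite set where $\|\zeta_p\|$ is maximal is forward invariant and consists of points of local degree $d^2$. It is therefore totally invariant. Replacing $f$ by an iterate and $C$ by an image, we obtain $p\in C$ with $f^{-1}(p)=\{p\}$ and $\zeta(p)>0$.

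Let $c(f^n)=(f^n_*\operatorname{ord}_p)(\mathfrak m_p)$ and $c_\infty=\lim c(f^n)^{1/n}$. By (3.2), the largest coordinate of $U^{*n}e_p$ is $d^{-n}c(f^n)$. So $c_\infty\le d$. If $c_\infty<d$, then $U^{*n}e_p\to0$ weakly, whereas $\langle U^{*n}e_p,\zeta\rangle=\zeta(p)>0$. Thus $c_\infty=d$.

By [FJ2, Theorem 4.2], there is $\nu_\star\in\mathcal V$ with $f_*\nu_\star=c_\infty\nu_\star$. Moreover, if $\nu_\star$ is not quasimonomial, every $\nu<\nu_\star$ close to $\nu_\star$ satisfies $f_*\nu=c_\infty\nu'$ with $\nu'\in\mathcal V$ and $\nu'>\nu$. For divisorial $\nu$ this would give $\|\zeta_{f_*\nu}\|>d\|\zeta_\nu\|$, contrary to (3.2). So $\nu_\star$ is quasimonomial and fixed, which contradicts Proposition 3.3. $\square$

## 4. Convergence to the Green current

Let $C\subset\mathbb P^2$ be small and wandering. Take $L=\mathcal O(1)$, and divide $S_n$ and $u_n$ by $\deg C$. Thus $S_n=[C_n]/\deg C_n=T+dd^cu_n$. Let $X$ be the normalization of $C$ and $\phi_n:X\to\mathbb P^2$ the map induced by $f^n$. Then $S_n=N_n^{-1}\phi_{n*}[X]$.

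**Proposition 4.1.** *A subsequence of $(S_n)$ converges to $T$.*

*Proof.* Restrict $n$ to the subsequence of Corollary 3.4(2). After extraction, $u_n\to u$ in $L^1$, and
$$a_m(q)=\lim_n\,(S_n\wedge S_m)(\{q\})$$
exists for all $m$ and all algebraic $q$. Put $a_m=\sum_qa_m(q)$ and $S=T+dd^cu$.

*Step 1: $\sum_ma_m\le3$.* This is a defect relation, which we prove with the filtration of Corvaja and Zannier [CZ].

Let $Q_m$ be an equation of $C_m$, of degree $\delta_m$. For $x\in X$ put $t_m(x)=\operatorname{ord}_x(Q_m\circ\phi_n)/\delta_m$, so that
$$(S_n\wedge S_m)(\{q\})=N_n^{-1}\sum_{\phi_n(x)=q}t_m(x).$$
Fix $M$ and a finite set $F$ of algebraic points, and put $F_n=\phi_n^{-1}(F)$. Let $e(x)\ge1$ be the order at $x$ of the pullback of the maximal ideal of $\phi_n(x)$. By our choice of subsequence, $\sum_{F_n}e(x)=o(N_n)$. For distinct $m,m'\le M$, the Nullstellensatz gives $\min(t_m,t_{m'})=O(e)$ on $F_n$. Hence
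$$\sum_{x\in F_n}\sum_{m\le M}t_m(x)\le\sum_{x\in F_n}\max_{m\le M}t_m(x)+o(N_n).\tag{4.1}$$

The $C_n$ are distinct curves of height zero over one number field, so $\deg C_n\to\infty$ by Northcott's theorem. Fix $k$. For large $n$, the forms of degree $k$ therefore pull back injectively to $X$, giving a space of dimension $r_k=\binom{k+2}2$.

Let $s(x)\ge\binom{r_k}2$ be the sum of the $r_k$ vanishing orders of this space at $x$. Plücker's formula gives
$$\sum_{x\in X}\Big(s(x)-\tbinom{r_k}2\Big)=kr_kN_n+O_k(1).$$
So $\sum_{F_n}s(x)\le kr_kN_n+o(N_n)$. On the other hand, filtering the forms by powers of $Q_m$ gives
$$s(x)\ge\delta_mt_m(x)\sum_{1\le j\le k/\delta_m}r_{k-j\delta_m}\ge\big(\tfrac13-\varepsilon_k\big)\,kr_k\,t_m(x)\qquad(m\le M),$$
where $\varepsilon_k\to0$. Insert this in (4.1), and let $n\to\infty$ and then $k\to\infty$. We obtain $\sum_{m\le M}\sum_{q\in F}a_m(q)\le3$, as required.

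*Step 2: $u$ is constant.* Write the Fubini–Study form as $\omega=T+dd^c\psi$, with $\psi$ continuous. Fix $m$. The probability measures $S_n\wedge S_m$ are Galois invariant, and their mean height tends to zero by Lemma 2.1.

By (H2) on $C_m$, all but finitely many Galois orbits of sufficiently small height give $\psi$ an average within any prescribed error of $\int\psi\,T\wedge S_m$. A finite set has limiting mass at most $a_m$. Therefore
$$\limsup_n\Big|\int\psi\,(S_n-T)\wedge S_m\Big|\le2\|\psi\|_\infty a_m .$$
Integration by parts on $C_m$ gives
$$\int u_n\,S_m\wedge\omega=\int u_n\,S_m\wedge T+\int\psi\,(S_n-T)\wedge S_m.$$
The first term on the right tends to zero by Lemma 2.1. Fatou's lemma gives $\int u\,S_m\wedge\omega\ge-2\|\psi\|_\infty a_m$. Let $m\to\infty$ along the subsequence. Since $a_m\to0$ and $u$ is upper semicontinuous,
$$\int u\,S\wedge\omega\ge0 .$$
Also $\int u\,T\wedge\omega=\int u\,d\mu+\int\psi\,dd^cu\wedge T=0$.

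Put $w_j=\max(u,-j)$. Identity (3.1), with $\omega$ in place of $T$, yields
$$\int dw_j\wedge d^cw_j\wedge\omega=\int w_j\,(T-S)\wedge\omega\le\int w_j\,T\wedge\omega\longrightarrow0.$$
So $u$ is constant and $S=T$. $\square$

## 5. Proof of Theorem C

Assume that $f$ is not Lattès and has no totally invariant curve. Both assumptions pass to iterates. Let $\mu=T^2$ and $J=\operatorname{supp}\mu$, and let $\sigma_T=T\wedge\omega$ be the trace measure. Recall that $\mu$ is mixing and that $f^*\mu=d^2\mu$. By Berteloot–Dupont [BeD], since $f$ is not Lattès, $\mu$ is singular with respect to Lebesgue measure.

**Lemma 5.1.** *The current $T$ has rank one at $\sigma_T$-almost every point. Hence every positive current $R\le T$ equals $\varphi T$ for some $0\le\varphi\le1$, and is directed by the same line field as $T$.*

*Proof.* The singular measure $\mu$ dominates the square of the absolutely continuous part of $T$. So this part has rank at most one.

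For the singular part we apply the theorem of De Philippis and Rindler [DR, Theorem 1.1] to the equation $dT=0$. It says that, almost everywhere for the singular part, the density $\tau=dT/d\sigma_T$ satisfies $\xi\wedge\tau=0$ for some real covector $\xi\ne0$. This is impossible if $\tau$ is nondegenerate. $\square$

**Lemma 5.2.** *Let $\pi:Y\to\mathbb P^2$ be finite and surjective, with $Y$ normal, and let $\pi F=f^k\pi$. Then $F$ has no totally invariant curve.*

*Proof.* Otherwise, after iterating, some curve $\Gamma$ satisfies $F^*\Gamma=d^k\Gamma$. Ramification indices are multiplicative, so $f^k$ has index $d^k$ along the invariant curve $\pi(\Gamma)$. Comparing degrees shows that $\pi(\Gamma)$ is totally invariant. $\square$

By Briend–Duval [BD1], along almost every backward orbit for $\mu$, the inverse branches are defined on a fixed ball and contract it. Restrict to a set of backward orbits of positive measure on which this is uniform, and use mixing. We obtain a ball $B$ with $\mu(B)>0$, a constant $c_0>0$, and sets $\mathcal G_n$ of inverse branches of $f^n$ on $B$, such that
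$$\max_{g\in\mathcal G_n}\operatorname{diam}g(B)\to0,\qquad\liminf_n\mu\Big(A\cap\bigcup_{g\in\mathcal G_n}g(B)\Big)\ge c_0\,\mu(A)\tag{5.1}$$
for every Borel set $A$. The sets $g(B)$, $g\in\mathcal G_n$, are disjoint, and each has measure $d^{-2n}\mu(B)$. In particular:

**(5.2)** *If an open set $V$ meets $J$, then for large $n$ at least $c(V)d^{2n}$ inverse branches of $f^n$ map $B$ into $V$, where $c(V)>0$.*

Property (5.2) persists when $B$ is shrunk. We always shrink $B$ so as to keep $\mu(B)>0$.

### 5.1. Two transverse families of graphs

Consider currents $\int[y=h(x)]\,d\lambda(h)\le T$, with $\lambda$ a finite measure on a compact family of holomorphic functions. The potential $\int\log|y-h(x)|\,d\lambda$ is then continuous. So $\lambda$ has no atoms, and by Fubini's theorem the product of two such currents is the integral of the intersection divisors of the graphs.

**Lemma 5.3.** *In suitable affine coordinates there are a disc $\Delta$, disjoint compact sets $K_1,K_2\subset\mathbb C$, and currents*
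$$T_i=\int_{\mathcal H_i}[y=h(x)]\,d\lambda_i(h)\le T\quad\text{on }\Delta\times\mathbb C\qquad(i=1,2)$$
*with $T_1\wedge T_2\ne0$. Here $\mathcal H_i$ is compact, and $h'(\Delta)\subset K_i$ for $h\in\mathcal H_i$.*

*Proof.* The first two steps adapt arguments of Dujardin [Du] and Dinh [Di].

*Step 1: graphs.* Choose coordinates so that $x\circ\phi_n$ and $y\circ\phi_n$ are nonconstant, and so that the line field of $T$ is vertical only on a $\sigma_T$-null set. Tile the $x$-plane by squares $Q$ of side $r$ whose boundaries carry no mass of $T$.

Call a component of $(x\circ\phi_n)^{-1}(Q)$ *good* if it has degree one over $Q$ and $y\circ\phi_n$ omits $0,1,\infty$ on it. A component of degree $k\ge2$ contains at least $k/2$ ramification points, counted with multiplicity. By Riemann–Hurwitz, the degrees of the bad components, summed over all squares, total at most $7N_n+O(1)$.

By Montel's theorem, the good parts subconverge to a current $T_r\le T$ which is an integral of graphs over each square. Moreover
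$$\int(T-T_r)\wedge i\,dx\wedge d\bar x=O(r^2).\tag{5.3}$$
By Lemma 5.1 and the choice of coordinates, the mass of $T-T_r$ on compact sets tends to $0$ as $r\to0$.

*Step 2: $T_r\wedge T_r\ne0$ for small $r$.* Fix a cutoff function $\eta\ge0$ on $\mathbb C^2$ with $\int\eta\,d\mu>0$. Let $\chi_r(x)$ be a fixed bump function, rescaled and repeated in each square. By averaging over translates of the tiling, we can arrange that $\int\chi_r\eta\,d\mu\ge c>0$.

Write $T=dd^cG$, and choose a smooth $G_\varepsilon$ within $\varepsilon$ of $G$ on $\operatorname{supp}\eta$. Then
$$\int\chi_r\eta\,(T-T_r)\wedge T=\int(G-G_\varepsilon)\,dd^c(\chi_r\eta)\wedge(T-T_r)+\int\chi_r\eta\,dd^cG_\varepsilon\wedge(T-T_r).$$
The forms $\pm dd^c(\chi_r\eta)$ are bounded by a constant times $r^{-2}i\,dx\wedge d\bar x+i\,dy\wedge d\bar y$. So the first term is $O(\varepsilon)$ by (5.3). The second tends to $0$ with $r$. Since $T^2-T_r^2\le2(T-T_r)\wedge T$, we get $T_r^2\ne0$ over some square $Q$.

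*Step 3: transversality.* Write $T_r=\int[y=h(x)]\,d\lambda$ over $Q$. Let $k$ be the least multiplicity of an isolated zero of $h-\tilde h$, for $h,\tilde h\in\operatorname{supp}\lambda$. Suppose it is attained by $h_0,\tilde h_0$ at the centre of a small disc $\Delta$.

For $h,\tilde h$ in the support and close to $h_0,\tilde h_0$, Rouché's theorem and minimality give
$$h-\tilde h=(x-a(h,\tilde h))^k\,v\quad\text{on }\Delta,$$
with $v$, $v^{-1}$ and $v'$ uniformly bounded. The set $A$ of points $a(h_0,\tilde h)$ carries a nonzero measure dominated by $T\wedge[y=h_0(x)]$. So $A$ is not polar.

Suppose that $k\ge2$. Choose $h_j\to h_0$ in the support, with $\epsilon_j=h_j-h_0\not\equiv0$. At $a(h_0,\tilde h)$, the functions $\epsilon_j$ and $h_j-\tilde h$ have the same value and the same derivative. Hence
$$|\epsilon_j|\le\text{const}\cdot|\epsilon_j'|^{k/(k-1)}\quad\text{on }A.$$
Put $M_j=-\log\sup_\Delta|\epsilon_j|\to\infty$. After extraction, $M_j^{-1}\log|\epsilon_j|$ converges in $L^1_{\rm loc}(Q)$ to a subharmonic function $w$, with $w\le-1$ on $\Delta$. Its pointwise upper limit equals $w$ outside a polar set. Hartogs's lemma and Cauchy's estimate give $\limsup M_j^{-1}\log|\epsilon_j'|\le w$ everywhere. So $w\le\frac k{k-1}w$ at some point where $-\infty<w\le-1$, which is absurd.

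Thus $k=1$. Shrink $\Delta$, and restrict $\lambda$ to small compact neighbourhoods of $h_0$ and $\tilde h_0$. $\square$

### 5.2. Rescaling

Rescaling $T$ along inverse branches is an idea of Berteloot and Dupont [BeD]. Here Bishop's compactness theorem replaces any assumption on Lyapunov exponents.

**Lemma 5.4.** *After shrinking $B$, one of the following holds.*

**(F)** *Some positive closed current $R\le T$ on $B$, directed by a holomorphic foliation, satisfies $R\wedge T\ge c\mu$ with $c>0$.*

**(R)** *In suitable holomorphic coordinates, $B$ is a ball centred at $0$, $\mu|_B$ is Lebesgue measure on $\mathbb R^2$, and*
$$T\ge T_\rho:=\int_{\mathbb R}\int_{\mathbb R}[y=\sigma x+b]\,db\,d\rho(\sigma),$$
*where $\rho\ne0$ is compactly supported and has no atoms.*

*Proof.* For $a\in C(\mathcal H_1)$ and $b\in C(\mathcal H_2)$, the product of the currents defined by $a\lambda_1$ and $b\lambda_2$ equals $\theta_{a,b}\,\mu$, with $|\theta_{a,b}|\le\|a\|\|b\|$. Along a subsequence we can choose $g_n\in\mathcal G_n$ with the following properties.

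1. For all $a,b$, the functions $\theta_{a,b}\circ g_n$ converge in $L^1(\mu|_B)$ to a constant $c(a,b)$.
2. The sets $g_n(B)$ converge to a point $(x_*,y_*)\in\Delta\times\mathbb C$, and $c(1,1)>0$.
3. The graphs of the projectivized Jacobian matrices $[Dg_n]:B\to\mathbb P^3$ have bounded volume.

For (1), it suffices to treat countably many pairs $(a,b)$. Approximation by continuous functions shows that a given integrable function has small mean oscillation on all but a proportion $o(1)$ of the sets $g(B)$.

For (2), apply (5.1) to a compact set of positive measure on which $\theta_{1,1}$ is bounded below. A definite proportion of the sets $g(B)$ then meet this set in a definite fraction of their measure.

For (3), the rational map $z\mapsto(f^n(z),[Df^n(z)^{-1}])$ is given by polynomials of degree $O(d^n)$. So the volumes of the graphs, summed over $\mathcal G_n$, total $O(d^{2n})$. All but an arbitrarily small proportion of them are therefore bounded.

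By Bishop's theorem, the graphs in (3) subconverge to an analytic cycle of degree one over $B$. Outside a proper analytic subset of $B$, this cycle is a graph and the maps converge locally uniformly. After shrinking $B$ we can write $Dg_n=\kappa_nM_n$, where $\kappa_n$ is a scalar function and $M_n\to M$ uniformly. The holomorphic matrix $M$ has constant rank, equal to $1$ or $2$.

Put $T_i^n=d^ng_n^*T_i\le T$. Then $T_1^n\wedge T_2^n=(\theta_{1,1}\circ g_n)\,\mu$.

*Rank one.* After shrinking $B$, the slope of the image of $M$ avoids one of the two compact sets, say $K_1$. The tangent directions of $T_1^n$ then converge uniformly to $\ker M$. Any limit $R$ of $T_1^n$ is directed by $\ker M$ and satisfies $R\wedge T\ge c(1,1)\mu$. This is (F).

*Rank two.* View the rows of $M_n$ as one-forms $\eta_{n,1},\eta_{n,2}$. The identities
$$d\log\kappa_n\wedge\eta_{n,j}=-d\eta_{n,j}$$
show that $d\log\kappa_n$ converges. Hence $g_n=z_n+r_n\Phi_n$, where $r_n\to0$ and $\Phi_n$ converges to a local biholomorphism. Shrink $B$ and use this limit as a chart.

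The pullbacks of the graphs $y=h(x)$ that meet $B$ become uniformly close to straight lines of slope $h'(x_*)$. Since $T_i^n\le T$, the measures $d^n\lambda_i$ induce locally bounded measures on the space of lines meeting $B$. Pass to limits, shrink $B$ slightly, and disintegrate by slope. We obtain currents
$$T_i^\infty=\int_{K_i}\int[y=\sigma x+b]\,d\nu_\sigma(b)\,d\rho_i(\sigma)\le T.$$

By (1), their product remains a constant multiple of $\mu$ when each is weighted by an arbitrary continuous function of the slope. So for $\rho_1\otimes\rho_2$-almost every $(\sigma,\tau)$,
$$\nu_\sigma\otimes\nu_\tau=c(\sigma,\tau)\,\mu\quad\text{on }B,\tag{5.4}$$
in the coordinates $\ell_\sigma=y-\sigma x$ and $\ell_\tau=y-\tau x$. The set $P$ of pairs for which (5.4) holds with $c(\sigma,\tau)>0$ has positive measure.

If some atom of $\rho_1$ or $\rho_2$ has a slice in $P$ of positive measure, the corresponding family of parallel lines gives (F). Otherwise, discard the atoms. By Fubini's theorem there are $\sigma\ne\sigma'$ and $\tau\ne\tau'$ such that $\{\sigma,\sigma'\}\times\{\tau,\tau'\}\subset P$ and $P_\tau=\{s:(s,\tau)\in P\}$ has positive measure. Place the origin at a point of $J\cap B$.

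The form $\ell_{\sigma'}$ is proportional to $\ell_\sigma+\beta\ell_\tau$ for some $\beta\ne0$. Compare (5.4) for $(\sigma,\tau)$ and $(\sigma',\tau)$ on the lines $\ell_\tau=t$. It follows that, on a fixed neighbourhood of $0$, the measure $\nu_\sigma$ is invariant under translation by $\beta t$ for every small $t\in\operatorname{supp}\nu_\tau$.

Let $V_\sigma\subset\mathbb C$ be the real subspace of directions in which the distributional derivative of $\nu_\sigma$ vanishes near $0$. All sufficiently small translations $\beta t$ lie in $V_\sigma$. Otherwise their normalized components orthogonal to $V_\sigma$ would accumulate on a further such direction. Using the symmetric argument as well, we get, near $0$,
$$\beta\operatorname{supp}\nu_\tau\subset V_\sigma\subset\operatorname{supp}\nu_\sigma,\qquad\beta'\operatorname{supp}\nu_\sigma\subset V_\tau\subset\operatorname{supp}\nu_\tau,$$
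with $\beta'\ne0$. So $V_\sigma$ and $V_\tau$ have the same dimension, and near $0$ the measure $\mu$ is Haar measure on $V_\sigma\times V_\tau$. Since $\mu$ is singular and has no atoms, that dimension is one.

Take suitable multiples of $(\ell_\tau,\ell_\sigma)$ as new coordinates, so that $\mu$ is Lebesgue measure on $\mathbb R^2$. For $s\in P_\tau$, equation (5.4) forces the corresponding lines to have real slope. It also forces $\nu_s$ to be a positive multiple of Lebesgue measure on $\mathbb R$ near $0$. The neighbourhood is uniform because the slopes are bounded. This is (R). $\square$

Let $\mathcal S$ be the semigroup of all inverse branches $g:B\to B$ of iterates of $f$. We write $n(g)$ for the order of the iterate.

### 5.3. Case (R) does not occur

Each $g\in\mathcal S$ preserves $\mathbb R^2$ and has constant Jacobian $\pm d^{-2n(g)}$. The currents $T_g=d^{n(g)}g^*T_\rho$ satisfy $T_g\le T$ and $T_g\wedge T\ge c\mu$, where $T_\rho^2=c\mu$ and $c>0$.

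*If $T_g$ and $T_{g'}$ are not mutually singular, then $h=g'\circ g^{-1}$ is affine.* Indeed, at $z\notin\mathbb R^2$ the current $T_\rho$ is directed by $\operatorname{Im}z$. By Lemma 5.1, the real-analytic function
$$\det\big(Dh(z)\operatorname{Im}z,\ \operatorname{Im}h(z)\big)$$
vanishes on a set of positive trace measure for $T_\rho$. As $\rho$ has no atoms, it vanishes on open pieces of uncountably many hyperplanes $\operatorname{Im}(y-\sigma x)=0$. So it vanishes identically.

Expanding at $z=a+itv$, with $a,v$ real, gives $\det(D^2h(v,v),Dh\,v)=0$. Thus $D^2h(v,v)=\ell_a(v)\,Dh\,v$ for a linear form $\ell_a$. Taking traces gives $\frac32\ell_a=d\log\det Dh=0$, so $h$ is affine.

At most $1/c$ of the $T_g$ can be mutually singular. So the pullbacks by $\mathcal S$ of the standard affine structure form a finite set, which $\mathcal S$ permutes. Every $g\in\mathcal S$ therefore becomes affine after composition with one of finitely many fixed elements of $\mathcal S$. By (5.2), for infinitely many $n$ there are at least $c'd^{2n}$ affine branches with $n(g)=n$, where $c'>0$.

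We have $T_\rho=dd^c\|\operatorname{Im}z\|$ for a norm on $\mathbb R^2$. For affine $g$, the bound $T_g\le T$ therefore bounds the matrices $d^{n(g)}Dg$. These matrices form a semigroup and have determinant $\pm1$. So they are orthogonal for some Euclidean structure.

Choose an affine branch $g_0$ of some $f^m$ with $g_0(B)\Subset B$, and put $D=g_0^{-1}$. The equation $\Psi D=f^m\Psi$ extends the inverse of our chart to a holomorphic map $\Psi:\mathbb C^2\to\mathbb P^2$ with discrete fibres. Every affine branch satisfies $f^{n(g)}\Psi=\Psi g^{-1}$. Hence $\Psi g^{-1}g'=\Psi$ whenever $g,g'$ are affine and $n(g)=n(g')$.

The group of Euclidean isometries of $\mathbb R^2$ preserving $\Psi$ is discrete. For infinitely many $n$, it has at least $c'd^{2n}$ elements moving the origin by $O(d^n)$. It is therefore crystallographic. Its translation lattice $\Lambda$ is mapped into itself by the linear part of $D$. So $\Psi$ and $D$ descend to $\mathbb C^2/\Lambda\simeq(\mathbb C^*)^2$.

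The forms $d^{-n}f^{n*}\omega$ have uniformly bounded local potentials. The equation $\Psi D=f^m\Psi$ then shows that, in any complex line, the image under $\Psi$ of a disc of radius $r\to\infty$ has area $O(r)$. By periodicity, $\Psi$ has finite area on each horizontal or vertical copy of $\mathbb C^*$. Thus it is rational in each variable separately, and so it is rational.

By Zariski's main theorem, $(\mathbb C^*)^2$ is an open subset of a normal projective surface $Y$ that is finite over $\mathbb P^2$. The map $D$ extends to a finite endomorphism of $Y$. The complement of the torus is a curve, because the torus is affine. It is totally invariant, because $D$ is proper on the torus. This contradicts Lemma 5.2.

### 5.4. Case (F) gives an algebraic web

Consider all singular holomorphic foliations on $B$ satisfying (F) with a fixed constant $c$. Two distinct foliations are tangent only on a $\sigma_T$-null set. By Lemma 5.1, the corresponding currents are mutually singular, so there are at most $1/c$ such foliations. The semigroup $\mathcal S$ permutes them. Their superposition is a *web* $W$, that is, a meromorphic section of the projectivization of a symmetric power of the cotangent bundle.

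**Lemma 5.5.** *The web $W$ extends to an algebraic web on $\mathbb P^2$ with $f^*W=W$.*

*Proof.* Let $V$ be a component of $B\cap f^{-n}(B)$ meeting $J$. Choose a local inverse $h$ of $f^n$, defined near a point of $J\cap B$, with values in $V$. By (5.2), some $g\in\mathcal S$ maps $B$ into the domain of $h$. Both $g$ and $hg$ preserve $W$, so $f^{n*}W=W$ on $V$.

Pulling back therefore defines consistent germs of webs along $J^\circ=J\cap\bigcup_nf^{-n}(B)$. They glue to a web, still denoted by $W$, on an open neighbourhood $O$ of $J^\circ$. By ergodicity, $\mu(O)=1$.

Let $P_l$ be the curve of critical values of $f^l$. Choose $y_0\in J\cap B$ outside all the $P_l$, and put $\varepsilon=1/(10d^2)$. We use two results of Briend and Duval [BD2].

- The preimages of $y_0$ equidistribute to $\mu$.
- There is $l$ with the following property. Let $\gamma$ be a simple arc starting at $y_0$, contained in a complex line and avoiding $P_l$. For large $n$, at least $(1-\varepsilon)d^{2n}$ inverse branches of $f^n$ are defined near $\gamma$, and map $\gamma$ to sets whose diameters tend uniformly to $0$.

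For large $n$, at least $(1-2\varepsilon)d^{2n}$ of these branches map $\gamma$ into $O$. For each such branch $g$, the web $g^*W$ continues the germ of $W$ at $y_0$ along $\gamma$.

Let $w_y$ be the resulting germ at the endpoint $y$. For all large $n$, it satisfies $f^{n*}w_y=W$ near at least $(1-2\varepsilon)d^{2n}$ points of $f^{-n}(y)$. At most one germ has this property, so $w_y$ does not depend on the arc. Using nearby arcs, we see that the $w_y$ form a web $\widetilde W$ on $\mathbb P^2\setminus P_l$.

Since $(1-2\varepsilon)d^{2n}>2\varepsilon d^{2n+2}$, some point of $f^{-n}(y)$ is counted both for $y$ and for $f(y)$, whenever both lie outside $P_l$. Thus $f^*\widetilde W=\widetilde W$.

The set of points near which $\widetilde W$ extends meromorphically is stable under $f^{-1}$, by pullback. It is stable under $f$, by taking traces of coefficients. Its complement is thus a totally invariant subset of $P_l$. The Zariski closure of this complement is also totally invariant, hence finite. By Levi's extension theorem, $\widetilde W$ is meromorphic on $\mathbb P^2$, and so it is algebraic. It agrees with $W$ near $y_0$, hence on $B$. $\square$

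### 5.5. Splitting the web

Endomorphisms preserving a web were classified by Favre and Pereira [FP]. In our situation a direct argument is available.

Let $\pi:Y\to\mathbb P^2$ be the normalization in the splitting field of the slopes of $W$. Since $f^*W=W$, the map $f$ lifts to a finite endomorphism $F$ of $Y$. After iterating, $F$ preserves each of the foliations that make up $\pi^*W$.

Put $L=\pi^*\mathcal O(1)$, and let $\widetilde Y$ be the minimal resolution. Let $\mathsf N\subset NS(\widetilde Y)_{\mathbb R}$ be the orthogonal complement of the exceptional curves. Weil divisors on $Y$ have classes in $\mathsf N$ by Mumford's pullback, and $F_*F^*=d^2$ on $\mathsf N$. The classes invariant under the deck group of $\pi$ are the multiples of $L$.

*(a) $K_Y\equiv\kappa L$ with $\kappa<0$.* The class $K_Y$ is deck invariant, so $K_Y\equiv\kappa L$. The ramification formula for $F$ gives $\kappa\le0$.

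By Nakayama's theorem ([Na, Theorem A]; see also [MZ]), a normal projective surface with $K_Y\equiv0$ and a non-invertible surjective endomorphism has a finite cover by an abelian surface, to which an iterate of the endomorphism lifts. So $\kappa=0$ would make $\mu$ absolutely continuous. Hence $\kappa<0$. In particular $p_g(\widetilde Y)=0$, so $H^{1,1}(\widetilde Y,\mathbb R)=NS(\widetilde Y)_{\mathbb R}$.

*(b) $Y$ has no curve of negative self-intersection.* This argument also goes back to Nakayama. Suppose that $\Gamma^2<0$. Then $F^*F_*\Gamma\equiv d^2\Gamma$ forces $F^{-1}(F\Gamma)=\Gamma$, and $F\Gamma$ is again negative. If $F$ is unramified along $\Gamma$, then $L\cdot F\Gamma=(L\cdot\Gamma)/d$. So the orbit of $\Gamma$ returns infinitely often to the components of the ramification divisor. It therefore contains a cycle, which is totally invariant. This contradicts Lemma 5.2.

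*(c) $\dim\mathsf N\ge2$.* Lift the current $R$ of (F) to a small open set of $Y$ on which $\pi$ is étale and $R\wedge\pi^*T\ne0$. It is directed by one of the invariant foliations, say $\mathcal F$. Choose a cutoff function $0\le\chi\le1$ with $\int\chi R\wedge\pi^*T>0$, and put
$$R_n=d^{-n}F^n_*(\chi R)\le d^{-n}F^n_*\pi^*T=\pi^*T.$$
Let $\omega_Y$ be a Kähler form in the class $L$. Then $\int R_n\wedge\omega_Y\to\int\chi R\wedge\pi^*T>0$. For a test one-form $\xi$ on the smooth locus, Cauchy–Schwarz gives
$$|\langle dR_n,\xi\rangle|\le\text{const}\cdot d^{-n}\Big(\int_{\operatorname{supp}\chi}R\wedge F^{n*}\omega_Y\Big)^{1/2}=O(d^{-n/2}).$$

By the Skoda–El Mir theorem, a limit of $(R_n)$ therefore defines a nonzero closed current $R_\infty\le\pi^*T$ on $\widetilde Y$. It is continuous and directed by $\mathcal F$, so $R_\infty^2=0$. Its class $\alpha$ and the class $L-\alpha$ are both nef, so $\alpha\in\mathsf N$. Since $\alpha\ne0$ and $\alpha^2=0$, it is not proportional to $L$.

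*(d) Two fibrations.* Let $\beta\in\mathsf N$ satisfy $\beta^2=0$ and $\beta\cdot L>0$. By (b) and the Hodge index theorem, $\beta$ is nef. By (a), $K_{\widetilde Y}\cdot\beta<0$.

The cone theorem writes $\beta$ as a pseudo-effective class plus a positive multiple of a curve $\Gamma$ with $K_{\widetilde Y}\cdot\Gamma<0$. Then $\beta\cdot\Gamma=0$. By minimality of the resolution, $\Gamma$ is not exceptional. By (b) and the Hodge index theorem, the class of its image in $Y$ is proportional to $\beta$.

So every isotropic ray of $\mathsf N$ is rational. Together with (c), this forces $\dim\mathsf N=2$, and there are exactly two such rays.

For each ray, Riemann–Roch gives $h^0(m\beta)\to\infty$. The moving part of $|m\beta|$ is orthogonal to $\beta$, hence proportional to it, and has square zero. It defines a fibration that contracts the exceptional curves. We obtain fibrations $p_i:Y\to B_i$ for $i=1,2$, and $(p_1,p_2)$ is finite. The map $F^2$ preserves both rays, so it induces maps $f_i$ of $B_i$. Both have degree $d^2$, because $F^*L=dL$.

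The current $\pi^*T$ is a positive combination of the pullbacks of the equilibrium measures of $f_1$ and $f_2$. Some deck transformation exchanges the two rays, and hence the two summands. If one of the two measures were absolutely continuous, both would be, and so would $\mu$. Therefore $B_i=\mathbb P^1$ and $f_i$ is not Lattès. By Lemma 5.2, $f_i$ has no exceptional point. This proves Theorem C. $\square$

## 6. Proofs of Theorems B and A

**Proof of Theorem B.** Suppose that $C$ is small and wandering. By Proposition 4.1, Theorem C applies. Its first case is excluded by Corollary 3.4. In the other two cases, a general specialization of the semiconjugacies, leaving $f$ unchanged, lets us assume that they are defined over $\overline{\mathbb Q}$.

In the third case, a component of the preimage of $C$ projects to a small curve for $(f_1,f_2)$. The theorem of Ghioca, Nguyen and Ye [GNY] says that such a curve is preperiodic when the $f_i$ have equal degrees and are not conjugate to power, $\pm$Chebyshev or Lattès maps. Both semiconjugacies are finite, so $C$ is preperiodic.

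In the Lattès case, $\mathbb P^2=A/G$ for an abelian surface $A$ and a finite group $G$, and $f$ lifts to an affine map $D$ of $A$ [BeD]. Take a fixed point of $D$ as the origin. The canonical height then pulls back to a Néron–Tate height. By the Bogomolov conjecture for abelian varieties, proved by Ullmo and Zhang [Ul, Z2], $C$ is the image of a torsion translate of an elliptic curve.

The linear part of $G$ acts irreducibly on $\mathbb C^2$, because $h^{1,1}(\mathbb P^2)=1$. It is normalized by the linear part of $D$. By Schur's lemma, some iterate of $D$ is scalar. This iterate preserves every elliptic subgroup of $A$, so $C$ is preperiodic.

Both cases contradict the assumption that $C$ is wandering. $\square$

**Proof of Theorem A.** We may assume that $f$ and $C$ are defined over $K=\overline{\mathbb Q}(V)$, for a smooth variety $V$. By Theorem B we may assume $\dim V>0$. Shrink $V$ so that every $f_s$ is an endomorphism and every $C_s$ is integral. For $s\in V(\overline{\mathbb Q})$, a place of $\overline K$ centred at $s$ gives a specialization map on points, which commutes with the dynamics.

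*Some $C_s$ contains infinitely many preperiodic points.* We follow [DFR1]. By the Shub–Sullivan theorem [SS], the multiplicity of a periodic point of $f_s$ as a fixed point of $f_s^n$ is bounded in $n$. So only finitely many periodic points of $f$ specialize to it. If the preperiodic points on $C$ land on infinitely many cycles, any $s$ will therefore do.

Otherwise they land on a finite union $P$ of cycles, with unbounded entry times. Choose $s$ so that no point of $f^{-1}(P)\setminus P$ specializes into $P_s$. Specialization then preserves entry times, so the specialized set is infinite.

By Theorem B, this $C_s$ is preperiodic. Let $Q\ne0$ be a homogeneous form over $\overline{\mathbb Q}$ vanishing on its orbit.

*The curve $C$ is preperiodic.* Let $v$ be the place of $K$ given by the order of vanishing at $s$, with value group $e^{\mathbb Z}$. It corresponds to a prime divisor on a smooth projective model of $K$, and $f$ has good reduction there.

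Gubler's theorem [Gu] is the analogue of (H2) over $K$, for the geometric canonical height. At $v$, the limit measure for $\mathbb P^2$ is the Dirac mass at the Gauss point. The limit measure for $C$ is the Dirac mass at the Berkovich point $\xi$ given by the generic point of the reduction of $C$.

If $C$ were wandering, a diagonal sequence of preperiodic points on the curves $f^n(C)$ would be generic in $\mathbb P^2$. It would follow that $\|Q\|_v(f^n\xi)\to1$, the value at the Gauss point. However, the reduction of $C$ is reduced, so $\xi$ has value group $e^{\mathbb Z}$. Also $Q\circ f^n$ vanishes on that reduction. Thus $\|Q\|_v(f^n\xi)\le e^{-1}$ for all $n$, a contradiction. $\square$
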